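\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,microtype,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\eps}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\n}{\mathfrak n}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\bs}{\backslash}
\newcommand{\dx}{\,d^\times\!}
\newcommand{\ms}[1]{\overline{|#1|^2}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[subsection]
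\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\title[Mean Square of Fourier Coefficients on $G_2$]{The Mean Square of the Fourier Coefficients of Cusp Forms on $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quaternionic modular forms on the exceptional group $G_2$ have Fourier coefficients $a(A)$ indexed by cubic rings. We show that for any non-zero cusp form of weight $k$, the sum of $|a(A)|^2$ over rings of discriminant at most $X$ is $X^{k+1/2+o(1)}$. Thus the Ramanujan-type bound $a(A)\ll \disc(A)^{k/2-1/4+\eps}$ is true in mean square and its exponent is exact. This holds at every level and comes from a theorem about arbitrary cusp forms on $G_2$.

The obstacle is that the Fourier expansion is along a Heisenberg group, so the coefficients carry a vanishing fraction of the mass seen by the Rankin--Selberg method. We isolate that fraction with the Hecke operators of the subgroup $\SL_3$ and bound it by counting isotropic vectors in lattices of rank seven.
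\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Context}
This paper determines the mean square size of the Fourier coefficients of cusp forms on $G_2$. Take a non-zero, cuspidal, quaternionic modular form of weight $k$. If it has level $1$, then up to sign it has one coefficient $a(A)$ for each totally real cubic ring $A$. Theorem \ref{main} shows that
\begin{equation}\label{intro}
\sum_{0<\disc A\le X}|a(A)|^2=X^{k+1/2+o(1)},
\end{equation}
and gives the same result at any level. There are $\asymp X$ terms in the sum. Both bounds in \eqref{intro} come from theorems \ref{upper} and \ref{lower}, which have no condition on the component at infinity.

These coefficients were defined by Gan, Gross, and Savin in \cite{GGS02}, and Pollack made the expansion explicit in \cite{Pol20}. There are many forms to consider: Dalal's formula \cite{Dal21} shows that the dimension of the level-$1$ cusp forms grows like $k^5$. A good deal is also known about the arithmetic of their coefficients; see \cite{Pol22} for example. Much less has been known about their size. The Hecke bound $a(A)\ll\disc(A)^{(k+1)/2}$ is in \cite[\S8]{GGS02}, and the same argument with Bessel's inequality bounds \eqref{intro} by $X^{k+1}$. I know of no earlier improvement on either for general cusp forms. (See \cite{McG26} for recent work on the Hecke bound in type $D_4$.)

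The right exponent is suggested by a conjecture of Gross. For certain lifts from $\GL_2$ and maximal $A$, it makes $a(A)^2$ a central $L$-value times $\disc(A)^{k-1/2}$. Its dihedral case is proved, with absolute values, in \cite{BHLS25}. For such lifts, the Lindel\"of hypothesis then predicts $a(A)\ll\disc(A)^{k/2-1/4+\eps}$. Formula \eqref{intro} says that this is the exact mean square exponent for every cusp form, whether or not its coefficients have anything to do with $L$-values. As consequences, we save $\disc(A)^{1/4-\eps}$ over the Hecke bound and get a Lindel\"of bound on average for the $L$-values of \cite{BHLS25} (corollaries \ref{pointwise} and \ref{lindelof}).

For holomorphic forms, the analog of \eqref{intro} comes from the method of Rankin and Selberg: by Parseval's identity, the mean square of the coefficients is the mean square of the form on a large horosphere. On $G_2$ the horosphere is an orbit of a Heisenberg group, and the $a(A)$ describe only the constant term along its center $Z$. What has to be shown is that averaging a cusp form over long closed $Z$-orbits produces full square-root cancellation.

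Several ingredients are borrowed. Recovering a form from its $Z$-constant term through the other maximal parabolic goes back to \cite[\S8]{GGS02}; the expansion along that parabolic is also used in \cite{KY24}. Sorting cubic rings by a value of their index form is familiar from arithmetic statistics, as in \cite{BHS20}. The lattices we use are Kneser neighbors, and controlling a lattice point count by a moment of the inverse length of the shortest vector is in the spirit of \cite{EMM98}. The one deep input is Mui\'c's classification \cite{Mui97} of the unitary dual of $p$-adic $G_2$.

\subsection{Summary}
Section \ref{setup} sets up the two Fourier expansions of a cusp form $\ph$. Section \ref{local} deduces from the unitary dual that the unramified components of $\ph$ behave like tempered representations on the long root subgroup $\SL_3$.

A reduced binary cubic form of discriminant $X$ usually has leading coefficient $n\approx X^{1/4}$. Section \ref{hecke} picks out the forms with leading coefficient divisible by $n$ by applying the $n$th Hecke operator of $\SL_3$ to $\ph$. The resulting function $\Phi_n$ has small $L^2$-norm and lives on a cover of degree about $n^5$. For $n\approx X^{1/4}$, the horosphere we have to integrate over also has volume about $n^5$. If it never overlapped itself, the $L^2$-bound would finish the proof.

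The overlaps come from short isotropic vectors in a lattice of rank seven. Sections \ref{hecke} and \ref{real} show that the mass of $\Phi_n$ near such vectors is bounded by Fourier coefficients of $\ph$ of smaller discriminant. Section \ref{upsec} turns this into a bootstrap that starts from the Hecke bound and converges to the optimal one. Section \ref{lowsec} feeds the upper bound back in to get the lower bound. Finally, section \ref{quat} specializes to quaternionic forms.

\subsection{Notation}
The following conventions are used everywhere.

\noindent Groups
\begin{itemize}
\item $G$ is split $G_2$ over $\Z$, $K=G(\Zh)$, and $K_\infty$ is the standard maximal compact subgroup of $G(\R)$.
\item $\alpha_1$ and $\alpha_2$ are the short and long simple roots, and $\beta=3\alpha_1+2\alpha_2$ is the highest root.
\item $Z$ is the root subgroup of $\beta$ and $U$ is the maximal unipotent subgroup.
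\item $[G]=G(\Q)\bs G(\A)$, and similarly for subgroups. Quotients of finite volume carry probability measure.
\end{itemize}
\noindent Estimates
\begin{itemize}
\item $e(x)=e^{2\pi ix}$ and $d^\times x=dx/x$.
\item $\tau$, $\tau_3$, and $\sigma_1$ are the usual divisor functions.
\item $x\sim X$ means $X\le x<2X$. A dyadic variable runs over integer powers of $2$.
\item In a range of integration, $x\asymp X$ means that $x/X$ and $X/x$ are at most some large constant. We enlarge this constant finitely many times.
\item $\eps>0$ is arbitrarily small. Implied constants may depend on $\eps$, the cusp form, and the fixed parameters $\theta,\delta$ below.
\end{itemize}

\section{$G_2$ Set-up}\label{setup}
\subsection{The Seven-Dimensional Representation}
Let $W=\Q^3$ with basis $e_1,e_2,e_3$. We realize $G$ on the trace zero split octonions $V=W\oplus\Q\oplus W^*$ as in \cite[\S2]{Pol18}. It preserves the quadratic form
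\[
\mathbf q(w)=w_0^2+\pr{w_+}{w_-},\qquad w=(w_+,w_0,w_-).
\]
The long root subgroups generate $H=\SL(W)$. The short root elements and their $H$-conjugates are, for $v\in W$ and $v^*\in W^*$,
\begin{align*}
j_+(v)w&=\big(w_+-2w_0v-\pr v{w_-}v,\ \ w_0+\pr v{w_-},\ \ w_-\pm v\times w_+\big),\\
j_-(v^*)w&=\big(w_+\pm v^*\times w_-,\ \ w_0-\pr{w_+}{v^*},\ \ w_-+2w_0v^*-\pr{w_+}{v^*}v^*\big).
\end{align*}
The two signs will not matter. For $h\in H$ we have $hj_\pm(\cdot)h^{-1}=j_\pm(h\,\cdot)$. Fix the $K_\infty$-invariant norm on $V(\R)$ for which the $e_i$ and $e_i^*$ are orthonormal.

The vectors $e_1,e_2,e_3$ have weights $2\alpha_1+\alpha_2$, $-\alpha_1$, and $-\alpha_1-\alpha_2$. We use the following coordinates on the torus:
\[
t(y,r)=\diag(1/r,1/y,ry)\in H(\R),\qquad t_r=t(r^{-1/2},r).
\]
The roots $\alpha_1$, $\alpha_2$, $3\alpha_1+\alpha_2$, $\beta$ take the values $y$, $1/(ry^2)$, $y/r$, $1/(yr^2)$ on $t(y,r)$.

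Let $P$ be the Heisenberg parabolic. Its derived group is $P^1=\SL_2\ltimes U_P$, where $\SL_2$ has roots $\pm\alpha_1$. The other maximal parabolic $Q$ stabilizes the line through $e_1$. The stabilizer of $e_1$ itself is $Q^1=\SL_2\ltimes U_Q$, where now $\SL_2$ has roots $\pm\alpha_2$. The center $C$ of $U_Q$ has roots $3\alpha_1+\alpha_2$ and $\beta$, and consists of the matrices
\[
c(t)=\begin{pmatrix}1&t\\0&1_2\end{pmatrix}\in H,\qquad t=(t_1,t_2).
\]

\subsection{Cusp Forms}
\begin{dfn}
A \emph{cusp form} is a vector-valued function $\ph$ on $[G]$ whose coordinates are cuspidal automorphic forms and which satisfies $\ph(g\kappa)=\sigma(\kappa)^{-1}\ph(g)$ for a finite-dimensional unitary representation $\sigma$ of $K_\infty K$.
\end{dfn}
Every cuspidal automorphic form is a coordinate of such a $\ph$, and the advantage is that $|\ph|$ is right $K_\infty K$-invariant. Fix $\ph$ and an integer $\n\ge1$ such that $\sigma$ is trivial on the kernel $K(\n)$ of the action of $K$ on $V(\Z/\n)$. Recall that $\ph$ and all its right derivatives are bounded.

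We will average $\ph$ along $C$ in two ways. For an integer $n\ge1$, let $\ph_{[n]}(g)$ be the average of $\ph(gc(t))$ over $t\in\n n^{-1}\Zh^2$. Next, fix a smooth probability density $\omega$ supported in the unit disc of $\R^2$ and put
\[
\ph^\De(g)=\int_{\R^2}\omega(t)\ph(gc(\De t))\,dt\quad\text{for }\De>1,\qquad \ph^1=\ph.
\]

\subsection{Horospheres}
Let $\cC=G/Q^1$ be the variety of non-zero isotropic vectors in $V$. For a function $F\ge0$ on $[G]$, define $\overline F$ on $\cC(\A)$ by
\[
\overline F(g^{-1}e_1)=\int_{[Q^1]}F(qg)\,dq.
\]
Then $\overline F$ is invariant under scaling by $\Q^\times$, and replacing $F$ by $F(\,\cdot\,g_0)$ replaces $\overline F(w)$ by $\overline F(g_0^{-1}w)$. We write adelic vectors as $(w_\infty,w_f)$. For real $w$, we abbreviate $\overline F(w,e_1)$ to $\overline F(w)$. Unfolding gives, for $\Psi\ge0$,
\begin{equation}\label{siegel}
\int_{[G]}F(g)\sum_{w\in\cC(\Q)}\Psi(g^{-1}w)\,dg=\int_{\cC(\A)}\overline F(w)\Psi(w)\,dw.
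\end{equation}
Each local factor of $dw$ is a multiple of the Leray measure of the quadric, so it is invariant under all of $\SO(V)$. We normalize the finite ones to give the primitive vectors volume $1$. The radial part of $dw_\infty$ is a multiple of $\rho^5\dx\rho$, where $\rho=\|w_\infty\|$.

For a $\Zh$-lattice $\La\subset W(\A_f)$, put $L(\La)=\La\oplus\Zh\oplus\La^*$.

\begin{lem}\label{volumes}
\begin{enumerate}
\item The primitive isotropic vectors of $L(\La)$ have volume $1$. Those with $w_+\in d\La$ have volume at most $d^{-2}$.
\item The set of $w\in\cC(\R)$ whose $e_1$-coordinate, $e_1^*$-coordinate, and other coordinates are bounded by $B_1$, $B_2$, and $B_3$ respectively has volume $\ll B_1B_2B_3^3$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\GL(W)\subset\SO(V)$, we can take $\La=\Zh^3$ in (1). At $p$, the primitive isotropic vectors have Leray measure $1-p^{-6}$. If $p^i\mid w_+$ with $i\ge1$, then $p\mid w_0$ and $w_-$ is primitive. Solving for one coordinate of $w_+$ shows that these vectors have measure at most $(1-p^{-3})p^{-2i-1}$. For (2), the values of a non-degenerate form in five variables on a ball of radius $B_3$ have density $O(B_3^3)$.
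\end{proof}

\subsection{Two Fourier Expansions}
\subsubsection{Along $C$}
On $G(\R)$ we have $\ph=\sum_{\xi\in\Z^2}\ph_\xi$, where $\ph_\xi(c(t)g)=e(\xi\cdot t/\n)\ph_\xi(g)$. The function $\ph_{[n]}$ is the sum over $\xi\in n\Z^2$, so
\begin{equation}\label{parseval}
\ms{\ph_{[n]}}(g^{-1}e_1)=\int_{Q^1(\Z)\bs Q^1(\R)}\sum_{\xi\in n\Z^2}|\ph_\xi(qg)|^2\,dq\qquad(g\in G(\R)).
\end{equation}
The same holds for $\ph^\De$. Write $\cZ_C(r)$ for the term $\xi=0$ of \eqref{parseval} at $g=t_r$. For $b\in\Z$, put
\[
E_b(y,r)=\int_{U(\Z)\bs U(\R)}|\ph_{(b,0)}(u\,t(y,r))|^2\,du,\qquad E=\sum_{b\in\Z}E_b.
\]
Then $E_{-b}=E_b$. Applying Bessel's inequality to the derivatives of $\ph$ gives
\begin{equation}\label{decay}
\sum_b(1+|b|y/r)^iE_b(y,r)\ll_i1\qquad(i\ge0).
\end{equation}

For $g\in Q(\R)$, let $|\xi|_g$ be the norm of the linear form $t\mapsto\xi\cdot t'$, where $gc(t)g^{-1}=c(t')$. The $\xi$ with $\gcd\xi=b\ge1$ form the $\SL_2(\Z)$-orbit of $(b,0)$. Unfolding this orbit gives, for $\psi\ge0$ and an absolute constant $c_0>0$,
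\begin{equation}\label{unfold}
\int\sum_{\gcd\xi=b}\psi(|\xi|_{qt_r})|\ph_\xi(qt_r)|^2\,dq=c_0\int_0^\infty\psi(by/r)E_b(y,r)\,ry^2\dx y.
\end{equation}

\subsubsection{Local constancy}\label{thick}
By a theorem of Harish-Chandra, $\ph$ equals its convolution with some function in $C_c^\infty(G(\R))$. Therefore, for any fixed right derivative $\mathcal D$ and for $x$ in any fixed compact set,
\begin{equation}\label{star}
|\mathcal D\ph_\xi(gx)|\ll\ph_\xi^*(g):=\Big(\int_\Omega|\ph_\xi(gx')|^2\,dx'\Big)^{1/2},
\end{equation}
where $\Omega\subset G(\R)$ is a large compact set. For $x'\in\Omega$, write $t_rx'=q't_{r'}\kappa$ with $q'\in Q^1(\R)$ bounded, $r'\asymp r$, and $\kappa\in K_\infty$. This shows that \eqref{unfold} remains an upper bound, up to a constant, with $\ph^*_\xi$ on the left, provided that on the right we integrate over $r'\asymp r$ and replace $\psi(x)$ by $\sup_{x'\asymp x}\psi(x')$. In particular,
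\begin{equation}\label{Mbound}
\int\sum_{\xi\in m\Z^2}(1+D|\xi|_{qt_r})^{-4}\ph_\xi^*(qt_r)^2\,dq\ll\cM_m(r,D),
\end{equation}
where
\[
\cM_m(r,D)=\int_{r'\asymp r}\Big(\cZ_C(r')+\sum_{b\ge1,\ m\mid b}\int_0^\infty\frac{E_b(y,r')\,r'y^2}{(1+Dby/r')^4}\dx y\Big)\dx r'.
\]

\subsubsection{Along the Heisenberg group}
The constant term of $\ph$ along $Z$ is $\ph_Z=\sum_b\ph_{(b,0)}$. It expands along $U_P/Z$ as $\sum_f\ph_f$, where $f$ runs over non-zero binary cubic forms with $\n f$ integral \cite{GGS02}. The first two coefficients of $f$ are the frequencies on the root subgroups of $3\alpha_1+\alpha_2$ and $2\alpha_1+\alpha_2$. Thus $\ph_{(b,0)}$ is the sum over $\n f(1,0)=b$. Our main object is
\[
\cZ(\nu)=\int_{P^1(\Z)\bs P^1(\R)}|\ph_Z(g\,\beta^\vee(\sqrt\nu))|^2\,dg.
\]
The $Z$-orbits averaged over here have length $\n/\nu$, so square-root cancellation means that $\cZ(\nu)$ is about $\nu$.

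\begin{lem}\label{horocycle}
In (1)--(3), let $r=(\nu y)^{-1/2}$. Then:
\begin{enumerate}
\item $\cZ(\nu)\ll\int_{1/2}^\infty E(y,r)y^{-1}\dx y$.
\item $\int_{y\asymp Y}E(y,r)\dx y\ll(1+Y)\cZ(\nu)$.
\item $\int_{y\asymp Y}E_0(y,r)\dx y\ll Y\cZ(\nu)$.
\item For fixed $r$, $\cZ_C(r)\ll\int_0^{\sqrt{2/r}}E_0(y,r)ry^2\dx y$. If $rY^2\gg1$, then $\int_{y\asymp Y}E_0(y,r)\dx y\ll\cZ_C(r)$.
\end{enumerate}
\end{lem}
\begin{proof}
The quantity $\cZ(\nu)$ is the mean of the function $\sum_f|\ph_f|^2$ on the modular surface, and $E(y,r)$ is its mean on the closed horocycle of height $y$. Part (1) comes from the standard fundamental domain. Part (2) holds because the strip $y\asymp Y$ covers each point $O(1+1/Y)$ times.

A non-zero cubic has at most three roots in $\mathbb P^1(\Q)$, and $E_0$ involves only those $f$ with $f(1,0)=0$. Unfolding the sum over the roots gives $\int_0^\infty E_0\,y^{-1}\dx y\ll\cZ(\nu)$, and hence (3). Part (4) is the argument for (1) and (2) applied to the $\SL_2$ in $Q^1$, for which the height is $1/(ry^2)$.
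\end{proof}

\section{Unramified Components}\label{local}
\subsection{Satake Parameters}
By strong approximation, no local component of a cuspidal representation of $G$ is trivial. We need the spherical part of the classification in \cite{Mui97}.

\begin{thm}[Mui\'c]\label{muic}
Let $\pi_p$ be a non-trivial, irreducible, unitary, spherical representation of $G(\Q_p)$. View its Satake parameter $s_p$ as a $7\times7$ matrix. Its eigenvalues have one of the following forms:
\begin{enumerate}
\item They are positive real numbers, at most $p$.
\item They are $1,\zeta^{\pm1},\zeta^{\pm1}p^x,\zeta^{\pm1}p^{-x}$, where $\zeta=e(1/3)$ and $x\in[0,1/2]\cup\{1\}$.
\item They are $1,a^{\pm2},(ab)^{\pm1},(a/b)^{\pm1}$, where $a+a^{-1}$ and $b+b^{-1}$ are real and have absolute value at most $p^{1/2}+p^{-1/2}$.
\end{enumerate}
\end{thm}

We have sorted the list as in \cite{BM93}, by whether the centralizer of the compact part of $s_p$ is $G_2$, is $\SL_3$, or lies in $\SO_4$. Only two consequences are used. First, every eigenvalue has absolute value at most $p$. Second, for large $p$,
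\begin{equation}\label{gap}
\tr s_p\ge-p/2\qquad\text{or}\qquad\tr s_p=-p-p^{-1}.
\end{equation}
In case (3), this holds because the trace is $A^2+AB-1\ge-1-B^2/4$, with $A=a+a^{-1}$ and $B=b+b^{-1}$.

\subsection{Restriction to $\SL_3$}
Write $\Xi_G$ and $\Xi_H$ for the Harish-Chandra functions of $G$ and $H$.

\begin{lem}\label{tempered}
The spherical function $\omega_p$ of such a $\pi_p$ satisfies $|\omega_p|\le\Xi_H$ on $H(\Q_p)$.
\end{lem}
\begin{proof}
A dominant cocharacter is $\mu=i\beta^\vee+i'(2\alpha_1+\alpha_2)^\vee$ with $i,i'\ge0$. It pairs with the half sums of positive roots of $G$ and $H$ to give $3i+5i'$ and $2i+3i'$. The coroot $\beta^\vee$ is a weight of the seven-dimensional representation of the dual group, and the other coroot is a sum of two such weights. Hence every Weyl conjugate of $\mu$ has absolute value at most $p^{i+2i'}$ on $s_p$. The integral formula for $\omega_p$ now gives
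\[
|\omega_p(\mu(p))|\le p^{i+2i'}\Xi_G(\mu(p))\ll_p(1+i+i')^6p^{-2i-3i'}.
\]
The Weyl group of $G$ is generated by that of $H$ and by $-1$, so this proves that $\omega_p\in L^{2+\eps}(H(\Q_p))$ for all $\eps>0$. By \cite[Thms. 1 and 2]{CHH88}, a spherical unit vector with this property generates a tempered representation and has matrix coefficient at most $\Xi_H$.
\end{proof}

\section{The Hecke Operators of $\SL_3$}\label{hecke}
\subsection{Definition and Norm}
Let $\gamma_n=\diag(n,1,1)\in\GL(W)$ and $\La_n=\gamma_n^{-1}\Zh^3$. Define the \emph{volume} of a lattice in $W(\A_f)$ so that $\La_n$ has volume $n$.

\begin{dfn}
Let $K_H=H(\A_f)\cap K(\n)$ and put
\[
\cX_n=\{h\in H(\A_f):\gamma_nh\in\gamma_n+\n M_3(\Zh)\}/K_H,\qquad \Phi_n(g)=\sum_{h\in\cX_n}\ph(gh).
\]
Define $\Phi_n^\De$ from $\ph^\De$ in the same way.
\end{dfn}

The set $\cX_n$ is a product of local sets. At $p\nmid\n$, the map $h\mapsto h\La_1$ identifies it with the set of all volume-$1$ sublattices of $\La_n$. At $p\mid\n$, row reduction of $\gamma_nh$ shows that it consists of the cosets of the $c(t)$ with $t\in\n n^{-1}\Z_p^2$. Therefore
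\begin{equation}\label{bigcell}
n^2\ph_{[n]}(g)=\sum_{h\in\cX_n,\ h\La_1+\Zh e_1/n=\La_n}\ph(gh).
\end{equation}
It also follows that $|\Phi_n|$ and $|\ph_{[n]}|$ are right invariant under diagonal matrices in $H(\Zh)$.

\begin{prop}\label{norm}
Let $n_0$ be the largest divisor of $n$ composed of primes dividing $\n$. Then
\[
n^{-2}\De\,\|\Phi_n^\De\|_2^2\ll n_0(n\De)^\eps.
\]
\end{prop}
\begin{proof}
We can assume that the coordinates of $\ph$ lie in one irreducible representation. Write $n=n_0n_1$. By lemma \ref{tempered},
\[
\|\Phi_n^\De\|_2^2\le n_0^4\,\|\ph^\De_{[n_0]}\|_2^2\sum_{x,x'}\Xi_H(x,x'),
\]
where $x,x'$ run over the sublattices of index $n_1$ in $\La_{n_1}$ and $\Xi_H$ is evaluated on their relative position. The function $\Xi_H$ is the restriction of the Harish-Chandra function of $\GL_3$. In each variable, that is an eigenfunction of the $n_1$th Hecke operator with eigenvalue $n_1\tau_3(n_1)$. So the double sum is $n_1^2\tau_3(n_1)^2$.

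At the places $v\mid\n\infty$ we use only the general bound for $K$-finite matrix coefficients in rank at least two, \cite[Thm. 1.1]{Oh02}. Applied with the single root $\beta$, it gives
\[
\pr{\ph(\,\cdot\,c(t))}{\ph}\ll\prod_{v\mid\n\infty}(1+|t|_v)^{-1+\eps}\qquad\Big(t\in\prod_{v\mid\n\infty}\Q_v^2\Big).
\]
Averaging over $t$ yields $\|\ph^\De_{[n_0]}\|_2^2\ll(n_0\De)^{-1+\eps}$.
\end{proof}

\subsection{Moving Isotropic Vectors}
The rest of this section takes place at the finite primes. It therefore applies to $\ph^\De$ as well as to $\ph$, uniformly in $\De$.

\begin{lem}\label{move}
Work at one prime $p$. Let $\La$ have integer volume $m$, and let $a$ be an integer with $p\mid am$. Suppose $w$ is isotropic, $w_+$ is primitive in $\La$, $w_0\in a\Z_p$, and $w_-\in a\La^*$. Then there are $v\in am\La$ and $v^*\in a\La^*$ such that
\[
j_+(v)j_-(v^*)w=(w_+',0,0),\qquad w_+'\equiv w_+\pmod{am\La}.
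\]
\end{lem}
\begin{proof}
Choose $v^*\in a\La^*$ with $\pr{w_+}{v^*}=w_0$. Since $\La^*\times\La^*\subseteq m\La$, we get $j_-(v^*)w=(w_+',0,w_-')$ with $w_+'$ as claimed and $w_-'\in a\La^*$. The vector $w_+'$ is still primitive, so $am\La\times w_+'$ is its whole annihilator in $a\La^*$. By isotropy this contains $w_-'$. Choose $v\in am\La$ with $w_-'\pm v\times w_+'=0$. Then $\pr v{w_-'}=0$, so $j_+(v)$ leaves the first two components alone.
\end{proof}

\begin{lem}\label{orbit}
Let $\mathcal O_n$ be the set of primitive isotropic $w_f\in L(\La_n)$ such that $w_f\equiv e_1/n\pmod{\n L(\La_n)}$ and $w_+\notin p\La_n$ for all $p\mid n$. It has volume $\gg1$, and
\[
\ms{\Phi_n}(w,w_f)=\ms{\Phi_n}(w,e_1/n)\qquad(w\in\cC(\R),\ w_f\in\mathcal O_n).
\]
\end{lem}
\begin{proof}
The volume bound follows from lemma \ref{volumes}. The principal congruence subgroup of level $\n$ in $\SL(\La_n)$ permutes $\cX_n$, so it fixes $\Phi_n$. So do $j_+(\n n\La_n)$ and $j_-(\n\La_n^*)$: for $h\in\cX_n$ we have $n\La_n\subseteq h\La_1\subseteq\La_n$, so conjugating by $h^{-1}$ takes these elements into $K(\n)$.

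At $p\mid\n n$, lemma \ref{move} with $a=\n$, followed by an element of the congruence subgroup, moves $w_f$ to $e_1/n$. At the other primes, $G(\Z_p)$ fixes $\Phi_n$ and is transitive on primitive isotropic vectors.
\end{proof}

\subsection{Comparison on Horospheres}
We can now bound each of $\ph_{[n]}$ and $\Phi_n$ in terms of the other. The second bound covers every horosphere, however degenerate its position relative to $\La_n$.

\begin{prop}\label{compare}
For $w\in\cC(\R)$:
\begin{gather}
n^2\ms{\ph_{[n]}}(nw)\ll n^\eps\sum_{m\mid n}m^{-2}\ms{\Phi_m}(w,e_1/m),\label{down}\\
n^{-2}\int\ms{\Phi_n}(w,w_f)\,dw_f\ll n^\eps\sum_{ms\mid n}s^{-2}m^2\ms{\ph_{[m]}}(mw/s),\label{up}
\end{gather}
where the integral is over all primitive isotropic vectors of $L(\La_n)$.
\end{prop}

\begin{proof}[Proof of \eqref{down}]
Detect the condition in \eqref{bigcell} by M\"obius inversion over the lattices $\La$ with $e_1/n\in\La\subseteq\La_n$. Only those whose index $l$ in $\La_n$ divides $n$ and is prime to $\n$ occur. They correspond to subgroups of $\Z^2$, whose local M\"obius function is $1,-1,p$ for the quotients $0,\Z/p,(\Z/p)^2$ and is otherwise $0$. The coefficients for a given $l$ therefore have total absolute value at most $\sigma_1(l)$.

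Put $m=n/l$. The sum of $\ph(gh)$ over the $h\in\cX_n$ with $h\La_1\subseteq\La$ is $\Phi_m(gg_0)$. Here $g_0\in H(\A_f)$ is trivial away from $l$, and at $p\mid l$ it takes $(\La_m,e_1/m)$ to $(\La,e_1/n)$. Minkowski's inequality on $[Q^1]$ gives
\[
n^2\ms{\ph_{[n]}}(w,e_1/n)^{1/2}\le\sum_{lm=n}\sigma_1(l)\,\ms{\Phi_m}(w,e_1/m)^{1/2},
\]
which implies \eqref{down}.
\end{proof}

\begin{proof}[Proof of \eqref{up}]
Fix $w_f=(w_+,w_0,w_-)$. Partition $\cX_n$ into sets $\cX(\La)$ according to the lattice
\[
\La=h\La_1+\Zh w_+\subseteq\La_n.
\]
Let $\La$ have volume $m=n/l$, and let $s$ be the largest integer with $w_f\in sL(\La)$. Note that $w_f\in L(\La)$, and that $s\mid l$ since $lL(\La)\subseteq L(\La_n)$. The group $\La/h\La_1$ is cyclic of order $m$ with generator $w_+$. So at each $p\mid m$, the vector $w_+$ is primitive in $\La$ and $p\nmid s$. There are $m^2$ possibilities for $h\La_1$, so $|\cX(\La)|\ll m^2$.

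\emph{Step 1: one lattice.} At $p\mid m$, take $j=j_+(v)j_-(v^*)$ and $w_+'$ from lemma \ref{move} with $a=1$. Let $C_\La$ be the product over $p\mid m$ of the groups
\[
\{1+w_+'\otimes z\ :\ z\in\n\La_p^*,\ \pr{w_+'}z=0\}\subseteq H(\Q_p).
\]
This acts on $\cX(\La)$ from the left. Indeed $\gamma_n(w_+'\otimes z)h\equiv0\pmod\n$, and $C_\La$ fixes $\La$ and $w_+'$, while $w_+-w_+'\in m\La$ lies in every volume-$1$ sublattice of $\La$.

Fix a representative $h$ of an element of $\cX(\La)$. We define $g_0\in G(\A_f)$ with $g_0^{-1}w_f=se_1/m$ as follows.
\begin{itemize}
\item At $p\nmid m$, take $g_0=h\kappa$ for a suitable $\kappa\in G(\Z_p)$.
\item At $p\mid m$, the vector $mw_+'$ is primitive in $h\La_1$. Choose $\kappa\in H(\Z_p)$ with $h\kappa(se_1/m)=w_+'$ and take $g_0=j^{-1}h\kappa$.
\end{itemize}
At $p\mid m$, we have $h\kappa\La_m=\La$. So the elements of $C_\La$ are $x=h\kappa c(t)(h\kappa)^{-1}$ with $t\in\n m^{-1}\Z_p^2$, and
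\[
g_0c(t)=xh\cdot\big((xh)^{-1}j^{-1}(xh)\big)\kappa.
\]
The factor after $xh$ lies in $G(\Z_p)$. Its class modulo $K(\n)$ does not depend on $x$, since
\[
x^{-1}v-v\in\n m\La\subseteq\n h\La_1,\qquad x^{-1}v^*-v^*\in\n\La^*\subseteq\n(h\La_1)^*.
\]
The $C_\La$-orbit of $h$ therefore has $m^2$ elements, and the sum of $\ph(gxh)$ over it has absolute value $m^2|\ph_{[m]}(gg_0)|$. There are $O(1)$ orbits. Thus the part of $\Phi_n$ coming from $\cX(\La)$ has $L^2$-norm
\[
\ll m^2\,\ms{\ph_{[m]}}(mw/s)^{1/2}
\]
on the horosphere of $(w,w_f)$.

\emph{Step 2: counting lattices.} Let $d$ be the largest divisor of $n^2$ with $w_+\in d\La_n$. Choose a primitive $v_0\in\La_n$ with $w_+\in\Zh v_0$. For $\La$ with given $m$ and $s$, write $\La\cap\Zh v_0=l_1\Zh v_0$, where $l_1\mid l$. Since $w_+/s\in\La$, we get $sl_1\mid d$. For each $l_1$, there are $\sigma_1(l/l_1)$ choices for the image of $\La$ modulo $v_0$ and $l_1^2$ ways to lift it. So there are $O(l^{1+\eps}d/s)$ such lattices. By Minkowski's inequality,
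\[
\ms{\Phi_n}(w,w_f)^{1/2}\ll n^{1+\eps}d\sum_{ms\mid n}\frac ms\,\ms{\ph_{[m]}}(mw/s)^{1/2}.
\]
Now square this and use that $\int d^2\,dw_f\le\tau(n^2)$ by lemma \ref{volumes}.
\end{proof}

\section{The Real Place}\label{real}
Rings that are nearly reducible give cubic forms with unusually small leading coefficient. To see them we need $\ph^\De$, which cuts $\ph$ down to frequencies $|\xi|\ll1/\De$. This section proves the real counterpart of proposition \ref{compare}.

\subsection{Tilting a Horosphere}
\begin{lem}\label{tilt}
There is an $\eta_0>0$ with the following property. Let $D\ge1$, $0<\eta\le\eta_0$, and $g\in Q(\R)$. Let $j\in G(\R)$ satisfy $\dist(j,1)\le\eta/D$. Then:
\begin{enumerate}
\item For $|t|\le1$, we have $|\ph_\xi(gjc(Dt))-\ph_\xi(g)|\ll(\eta+D|\xi|_g)\ph_\xi^*(g)$.
\item For $\psi$ supported in the unit disc and bounded in $C^2$,
\[
\Big|\int\psi(t)\ph_\xi(gjc(Dt))\,dt\Big|\ll(1+D|\xi|_g)^{-2}\ph^*_\xi(g).
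\]
\end{enumerate}
\end{lem}
\begin{proof}
Grade the Lie algebra by the coefficient of $\alpha_1$. The degrees run from $-3$ to $3$, and degree $3$ is the Lie algebra of $C$. Write
\[
j=\begin{pmatrix}1&0\\z&1_2\end{pmatrix}\exp(A),\qquad z,A=O(\eta/D),
\]
with $A$ in degrees at least $-2$. Viewing $t$ as an element of degree $3$, we have $[t,[t,A]]=0$. A matrix multiplication in $H$ then gives $jc(Dt)=c(Dt')j_t$, where
\[
t'=\frac t{1+Dtz},\qquad j_t=\begin{pmatrix}(1+Dtz)^{-1}&0\\z&1_2+Dzt\end{pmatrix}\exp(A-D[t,A]).
\]
For $|t|\le1$, the map $t\mapsto t'$ is a diffeomorphism close to the identity. The element $j_t$ is within $O(\eta)$ of $1$. Both have bounded derivatives in $t$. Finally, $\ph_\xi(gjc(Dt))$ is $\ph_\xi(gj_t)$ times a character in $t'$ whose frequency has size $D|\xi|_g/\n$. Part (1) follows from \eqref{star}. Part (2) follows from \eqref{star} after integrating by parts twice in $t'$.
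\end{proof}

\subsection{Arbitrary Horospheres}
Let $\|w\|_\De$ be the norm of the vector obtained from $w$ by dividing the $e_1$-coordinate by $\De$ and multiplying the $e_1^*$-coordinate by $\De$. This operation lies in $\SO(V)$. For $|t|\ll\De$, the element $c(t)$ changes $\|\cdot\|_\De$ by a bounded factor.

\begin{prop}\label{realprop}
For $\De\ge1$, $\rho>0$, and $m\ge1$,
\[
\int_{\|w\|_\De\le\rho}\ms{\ph^\De_{[m]}}(mw)\,dw\ll\frac{\rho^5}\De\sum_{\substack{u\ll\De\\ \text{dyadic}}}u\min(1,u)^3\cM_m(m\rho u,1+u).
\]
\end{prop}
\begin{proof}
Fix $w$ with $\|w\|_\De\le\rho$ and put $w(t)=c(-t)w$. We claim that
\begin{equation}\label{jensen}
\ms{\ph^\De_{[m]}}(mw)\ll\De^{-2}\int_{|t|\ll\De}\cM_m\big(m\|w(t)\|,\,1+\|w(t)\|/\rho\big)\,dt.
\end{equation}
For $\De=1$ this follows from \eqref{parseval}, \eqref{star}, and \eqref{Mbound}, so let $\De>1$.

Let $w_1(t)$ be the $e_1$-coordinate of $w(t)$, and put $D(t)=1+|w_1(t)|/\rho$. This function has Lipschitz constant at most $1$. For $|t|\ll\De$, the other coordinates of $w(t)$ are $O(\rho)$. So $D(t)\asymp1+\|w(t)\|/\rho\ll\De$, and $w(t)$ makes an angle $O(1/D(t))$ with $\pm e_1$. The sign is harmless, since $\ms{\ph^\De_{[m]}}$ and its analogs below are even functions.

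Cover the disc $|t|\le\De$ by discs of bounded overlap with centers $t_i$ and radii $D_i=\eta_1D(t_i)$, for a small constant $\eta_1$. A smooth partition of unity gives
\[
\ph^\De_{[m]}(g)=\sum_i\frac{D_i^2}{\De^2}F_i(gc(t_i)),\qquad F_i(g)=\int\psi_i(t)\ph_{[m]}(gc(D_it))\,dt,
\]
with the $\psi_i$ as in lemma \ref{tilt}(2) and $\sum D_i^2\ll\De^2$. By Cauchy--Schwarz,
\[
\ms{\ph^\De_{[m]}}(mw)\ll\sum_i\frac{D_i^2}{\De^2}\,\ms{F_i}(mw(t_i)).
\]

Write $\pm mw(t_i)=(t_rj)^{-1}e_1$, where $r=m\|w(t_i)\|$, $j\in K_\infty$, and $\dist(j,1)\ll\eta_1/D_i$. If $D_i\ge1$, then lemma \ref{tilt}(2), Parseval's identity, and \eqref{Mbound} give
\[
\ms{F_i}(mw(t_i))\ll\cM_m(r,D(t_i)).
\]
If $D_i<1$, then $D(t_i)\ll1$ and the same bound follows directly from \eqref{star}. In both cases $\|w(t)\|\asymp\|w(t_i)\|$ on the $i$th disc. This proves \eqref{jensen}.

Now integrate \eqref{jensen} over $w$. Since $c(t)$ preserves $dw$, the result is
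\[
\ll\int_{\|w\|_\De\ll\rho}\cM_m(m\|w\|,1+\|w\|/\rho)\,dw.
\]
By lemma \ref{volumes}(2), the part of this region with $\|w\|\sim\rho u$ has volume $\ll(\rho u)(\rho/\De)(\rho\min(1,u))^3$.
\end{proof}

\section{The Upper Bound}\label{upsec}
\subsection{Counting Overlaps}
For $g\in G(\A)$, consider the lattice
\[
\cL_n(g)=g_\infty^{-1}\big(V(\Q)\cap g_fL(\La_n)\big)\subset V(\R).
\]
Let $\lambda_{n,\De}(g)$ be the minimum of $1$ and the $\|\cdot\|_\De$-lengths of its non-zero isotropic vectors. Put
\[
I_n(\De)=n^{-2}\De\int_{[G]}|\Phi_n^\De(g)|^2\lambda_{n,\De}(g)^{-3}\,dg.
\]

\begin{lem}\label{count}
The lattice $\cL_n(g)$ has $O((1+\rho)^6\lambda_{n,\De}(g)^{-3})$ isotropic vectors with $\|w\|_\De\le\rho$. Consequently,
\begin{equation}\label{A}
\int_{\|w\|_\De\le\rho}n^2\ms{\ph^\De_{[n]}}(nw)\,dw\ll n^\eps(1+\rho)^6\De^{-1}\sum_{m\mid n}I_m(\De).
\end{equation}
\end{lem}
\begin{proof}
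The form $\mathbf q$ is integral on the lattice and satisfies $|\mathbf q(w)|\ll\|w\|_\De^2$. So for a small constant $c_1$, the lattice vectors of length at most $c_1$ and all their differences are isotropic. These vectors span a totally isotropic subspace, which has dimension at most $3$. Hence there are $O(\lambda_{n,\De}^{-3})$ of them. The same bound holds for the number of lattice points in any set of diameter $c_1$, and $O((1+\rho)^6)$ such sets cover the part of the cone with $\|w\|_\De\le\rho$.

For \eqref{A}, apply \eqref{down} and lemma \ref{orbit}. Then use \eqref{siegel}, with $\Psi$ the indicator function of $\{\|w\|_\De\le\rho\}\times\mathcal O_m$.
\end{proof}

\subsection{Bounding the $I_n$}
\begin{dfn}
Call $\theta\in(0,1]$ \emph{admissible} if $\int_{\nu'\asymp\nu}\cZ(\nu')\dx\nu'\ll\nu^{1-\theta}$ for all $\nu>0$.
\end{dfn}
Since $\ph$ is bounded, $\theta=1$ is admissible, and in general only small $\nu$ matter. For admissible $\theta$ and all $Y,R>0$, lemma \ref{horocycle}(2) gives
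\begin{equation}\label{Eblock}
\int_{y\asymp Y}\int_{r\asymp R}E(y,r)\dx r\dx y\ll(1+Y)(YR^2)^{\theta-1}.
\end{equation}
Parts (3) and (4) of the same lemma give
\begin{equation}\label{ZC}
\int_{r\asymp R}\cZ_C(r)\dx r\ll\sum_{\substack{Y\ll R^{-1/2}\\\text{dyadic}}}RY^3(YR^2)^{\theta-1}\ll R^{-2+3\theta/2}.
\end{equation}

\begin{lem}\label{Msum}
Let $\theta$ be admissible, $M,D\ge1$, and $r\ll MD$. Then
\[
\sum_{m\sim M}m\,\cM_m(r,D)\ll M^2r^{-2+3\theta/2}+M^\eps D^{-1}r^{2\theta}.
\]
\end{lem}
\begin{proof}
The first term comes from \eqref{ZC}. Each remaining $b$ is at least $M$ and occurs for at most $\tau(b)$ values of $m$. Put $y_0=r/(MD)\ll1$. Then
\[
\frac{\tau(b)}{(1+Dby/r)^4}\ll\frac{M^\eps(b/M)^{1/2}}{(1+(b/M)(y/y_0))^4}\ll M^\eps\min\big((y_0/y)^{1/2},(y_0/y)^4\big).
\]
By \eqref{Eblock}, these $b$ contribute at most a constant times
\[
M^{1+\eps}r^{2\theta-1}\sum_{Y\text{ dyadic}}\min\big((y_0/Y)^{1/2},(y_0/Y)^4\big)Y^{1+\theta}(1+Y)\ll M^{1+\eps}r^{2\theta-1}y_0.\qedhere
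\]
\end{proof}

\begin{prop}\label{Ibound}
If $\theta$ is admissible, then for all $N,\De\ge1$,
\[
\sum_{n\le N}\frac{I_n(\De)}n\ll(N\De)^{3\theta/2+\eps}.
\]
\end{prop}
\begin{proof}
Let $T\ge1$. Bound $\lambda_{n,\De}^{-3}$ by $T^3$ plus the sum of $\|w\|_\De^{-3}$ over the primitive isotropic lattice vectors with $\|w\|_\De\le1/T$. Then proposition \ref{norm}, \eqref{siegel}, and \eqref{up} give
\[
I_n(\De)\ll T^3n_0(n\De)^\eps+n^\eps\De\sum_{ms\mid n}\frac{m^2}{s^2}\int_{\|w\|_\De\le1/T}\ms{\ph^\De_{[m]}}(mw/s)\frac{dw}{\|w\|_\De^3}.
\]
The measure $\|w\|_\De^{-3}dw$ is homogeneous of degree $2$. So substituting $w\mapsto sw$ bounds every term by the one with $s=1$.

Divide by $n$ and sum, noting that $\sum_{n\le N}n_0/n\ll N^\eps$. Split into dyadic ranges $m\sim M\le N$ and $\|w\|_\De\sim\rho\le1/T$. By proposition \ref{realprop} and lemma \ref{Msum}, each range contributes at most $O(N^\eps)$ times
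\begin{multline*}
\rho^2\sum_{\substack{u\ll\De\\\text{dyadic}}}u\min(1,u)^3\Big(\frac{(M\rho u)^{3\theta/2}}{(\rho u)^2}+\frac{(M\rho u)^{2\theta}}{1+u}\Big)\\
\ll(M\rho\De)^{3\theta/2}+\rho^2(M\rho\De)^{2\theta}.
\end{multline*}
Altogether,
\[
\sum_{n\le N}\frac{I_n(\De)}n\ll(N\De)^\eps\big(T^3+(N\De)^{3\theta/2}+T^{-2}(N\De)^{2\theta}\big).
\]
Take $T=(N\De)^{\theta/2}$.
\end{proof}

\subsection{The Bootstrap}
\begin{thm}\label{upper}
Every $\theta\in(0,1]$ is admissible. Equivalently, every cusp form satisfies
\[
\int_0^\nu\cZ(\nu')\dx\nu'\ll\nu^{1-\eps}\qquad(0<\nu\le1).
\]
\end{thm}
\begin{proof}
Let $\theta$ be admissible. It is enough to show that every number in $(17\theta/18,1]$ is too.

Let $\nu$ be small and put $\eta=\nu^{\theta/36}$. For dyadic $Y\ge1/2$, put $R=(\nu Y)^{-1/2}$, and let $\langle\,\cdot\,\rangle$ denote integration over $y\sim Y$ and $r\asymp R$ against $d^\times y\,d^\times r$. By lemma \ref{horocycle}(1), we have to bound $\sum_YY^{-1}\langle E\rangle$. The terms with $Y>1/\nu$ give $O(\nu)$. Since $R^{-2}=\nu Y$, it suffices to prove that
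\begin{equation}\label{goal}
\langle E\rangle\ll R^{-2}\nu^{-17\theta/18-O(\eps)}\qquad\text{when }1\le R\ll\nu^{-1/2}.
\end{equation}

\emph{The term $E_0$.} Lemma \ref{horocycle}(4) gives $\langle E_0\rangle\ll\int_{r\asymp R}\cZ_C(r)\dx r$. By \eqref{parseval}, $\cZ_C(r)\le\ms{\ph_{[n]}}(re_1)$ for every $n$. Apply \eqref{A} with $\De=1$ and $\rho\asymp1$, and average over $n\sim R$. Proposition \ref{Ibound} then gives $\langle E_0\rangle\ll R^{-2+3\theta/2+\eps}$, which is enough.

\emph{The terms $E_n$ with $n\sim N\ge1$.} By \eqref{decay}, we can assume that $NY/R\le\nu^{-\eps}$. This leaves $O(\log(1/\nu))$ dyadic values of $N$. Put
\[
\De=\max\Big(1,\frac{\eta R}{NY}\Big),\qquad\rho=\frac R{N\De}.
\]
Then $\nu^\eps Y\le\rho\le Y/\eta$ and $N\De\ll\nu^{-1/2-\eps}$. Let
\[
\mathcal U=\{(t_rj)^{-1}e_1\ :\ r\asymp R,\ j\in K_\infty,\ \dist(j,1)\le\eta/\De\}.
\]
For such $j$, for $g\in Q(\R)$, and for $|\xi|_g\asymp NY/R$, we have
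\[
|\ph_\xi(g)|^2\ll|\ph_\xi^\De(gj)|^2+\eta^2\ph_\xi^*(g)^2.
\]
For $\De=1$ this is trivial. For $\De>1$ it is lemma \ref{tilt}(1), since then $\De|\xi|_g\asymp\eta$. Take $g=qt_r$, sum over such $\xi$ with $\gcd\xi=n$, integrate over $q$, and average over $\mathcal U$. By \eqref{parseval}, \eqref{unfold}, and section \ref{thick},
\begin{multline}\label{twoterms}
RY^2\langle E_n\rangle\ll\frac1{\operatorname{vol}\mathcal U}\int_{\mathcal U}\ms{\ph^\De_{[n]}}(w)\,dw\\
+\eta^2RY^2\int_{y\asymp Y}\int_{r\asymp R}E_n\dx r\dx y.
\end{multline}

The set $n^{-1}\mathcal U$ has volume $\asymp(\eta\rho)^5$. Its elements have $e_1$-coordinate $\asymp\rho\De$ and five middle coordinates $O(\rho)$. By isotropy, their $e_1^*$-coordinate is $O(\rho/\De)$. So $\|w\|_\De\ll\rho$ on this set. By \eqref{A} and proposition \ref{Ibound}, the sum over $n\sim N$ of the first term in \eqref{twoterms} is
\[
\ll\frac{(1+\rho)^6}{(\eta\rho)^5}\,(N\De)^{-1+3\theta/2+\eps}\ll\frac{\rho^2}{\eta^5R}\,\nu^{-3\theta/4-O(\eps)}\le\frac{Y^2}{\eta^7R}\,\nu^{-3\theta/4-O(\eps)}.
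\]
Bounding the sum of the second terms by \eqref{Eblock}, we get
\[
\sum_{n\sim N}\langle E_n\rangle\ll R^{-2}\big(\eta^{-7}\nu^{-3\theta/4-O(\eps)}+\eta^2\nu^{-\theta}\big).
\]
With our choice of $\eta$, this proves \eqref{goal}.
\end{proof}

\section{The Lower Bound}\label{lowsec}
From now on, \eqref{Eblock}, \eqref{ZC}, and proposition \ref{Ibound} hold with $\theta$ arbitrarily small. In this section $\De=1$ and $p\nmid2\n$ is a large prime.

\subsection{Three Lemmas on $\Phi_p$}
By \eqref{bigcell},
\begin{equation}\label{Phip}
\Phi_p=p^2\ph_{[p]}+\sum_{i=0}^p\ph(\,\cdot\,h_i).
\end{equation}
Here the $h_i\La_1$ are the volume-$1$ sublattices of $\La_p$ that contain $e_1/p$. We take $h_i\in H(\Q_p)$ block diagonal with $h_ie_1=e_1/p$.

\begin{lem}\label{big}
Suppose $\ph_f\ne0$ for some $f$ with $\disc f\ne0$. Then $\|\Phi_p\|_2\gg p$ for a set of primes of positive density.
\end{lem}
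\begin{proof}
By orthogonality, we can replace $\ph$ by an irreducible component with $\ph_f\ne0$. Two distinct elements of $\cX_p$ have relative position $\beta^\vee(p)$. The Hecke operator of $G$ for this double coset has degree $p+p^2+\dots+p^6$ and eigenvalue $p^3\tr s_p-1$; see \cite{Gro98}. Therefore
\[
\frac{\|\Phi_p\|_2^2}{\|\ph\|_2^2}=(p^2+p+1)\Big(1+\frac{p^3\tr s_p-1}{p^4+p^2+1}\Big)=\frac{p^3(\tr s_p+p+p^{-1})}{p^2-p+1}.
\]
By \eqref{gap}, either $\|\Phi_p\|_2\gg p$ or $\Phi_p=0$.

For a positive density of primes, $\n f$ has a simple root modulo $p$. After acting by $\SL_2(\Z)$, we can assume that $p$ divides its first coefficient but not its second. Each $\ph(\,\cdot\,h_i)$ is right invariant under $j_+(p^{-1}\Z_pe_1)$, so its $f$th Fourier coefficient vanishes on $G(\R)$. The $f$th coefficient of \eqref{Phip} is then $p^2\ph_f\ne0$.
\end{proof}

\begin{lem}\label{many}
Write $\lambda=\lambda_{p,1}(g)$ and fix a proper subspace of $\cL_p(g)/p\cL_p(g)$. If $\rho\lambda$ exceeds an absolute constant, then $\cL_p(g)$ has $\gg(\rho\lambda)^5$ primitive isotropic vectors of length at most $\rho$ that lie outside this subspace.
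\end{lem}
\begin{proof}
By strong approximation, the quadratic lattice $\cL_p(g)$ is isomorphic to $V(\Z)$. Reduction theory for the orthogonal group then writes it as the image of $V(\Z)$ under an isometry of $\mathbf q$ with operator norm $O(1/\lambda)$. For large $B$, the lattice $V(\Z)$ has $\gg B^5$ primitive isotropic vectors of length at most $B$.

Since $G(\Z)$ acts irreducibly on $V(\mathbb F_p)$, the translates of a non-zero vector by words of length at most $6$ in a fixed finite generating set span $V(\mathbb F_p)$. So each of our vectors can be moved outside the subspace by one of a fixed finite set of elements of $G(\Z)$.
\end{proof}

Put $J_p(\rho)=p^{-2}\ms{\Phi_p}(\rho e_1,e_1/p)$.

\begin{lem}\label{small}
If $1\le\rho\le p^{1/3}$, then $J_p(\rho)\ll p^2\ms{\ph_{[p]}}(p\rho e_1)+\cZ_C(\rho)+p^{-1}$.
\end{lem}
\begin{proof}
Choose a diagonal $g\in H(\A)$ with $g^{-1}e_1=(\rho e_1,e_1/p)$. Consider the bounded functions $F_i(q)=\ph(qgh_i)$ on $[Q^1]$. They are respectively invariant under the $p+1$ subgroups of index $p$ in a single lattice $C'\subset C(\Q_p)$. Let $F_i'$ be the average of $F_i$ over $C'$. Any two of the subgroups generate $C'$, so $\pr{F_i}{F_{i'}}=\pr{F_i'}{F_{i'}'}$ for $i\ne i'$.

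Passing from $F_i$ to $F_i'$ keeps the frequencies $\xi$ that lie on one line modulo $p$. By the symmetry under $\SL_2(\Z_p)\subset Q^1(\Q_p)$, every line gives the same norm. Averaging over the lines,
\[
\|F_i'\|_2^2\ll p^{-1}+\ms{\ph_{[p]}}(\rho e_1).
\]
By \eqref{decay} and \eqref{unfold}, the last term is $\cZ_C(\rho)+O(\rho^3/p^2)$. So $\|\sum F_i\|_2^2\ll p+p^2\cZ_C(\rho)$, and the lemma follows from \eqref{Phip}.
\end{proof}

\subsection{Conclusion}
\begin{thm}\label{lower}
Let $\ph$ be a cusp form with $\ph_f\ne0$ for some $f$ of non-zero discriminant. Then
\[
\int_0^\nu\cZ(\nu')\dx\nu'=\nu^{1+o(1)}\qquad\text{as }\nu\to0.
\]
\end{thm}
\begin{proof}
Only the lower bound is left. Put $N=\nu^{-1/2}$, fix $0<\delta<1/20$, and let $\eps$ be much smaller than $\delta$. Lemma \ref{big} gives $\sum_{p\sim N}p^{-2}\|\Phi_p\|_2^2\gg N/\log N$. By proposition \ref{Ibound}, the sets where $\lambda_{p,1}<N^{-\eps}$ contribute only $O(N^{1-2\eps})$ to this sum.

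Apply \eqref{siegel} to the vectors with $\|w_\infty\|\le N^{5\delta}$, with $w_f$ primitive in $L(\La_p)$, and with $w_+\notin p\La_p$. On these, $p^{-2}\ms{\Phi_p}$ equals $J_p(\|w_\infty\|)$. This follows from the proof of lemma \ref{orbit} at $p$ and from the invariance of $|\Phi_p|$ under the maximal compact subgroups at the other places. Lemma \ref{many} now gives
\[
\sum_{p\sim N}\int_0^{N^{5\delta}}J_p(\rho)\rho^5\dx\rho\gg N^{1+25\delta-6\eps}.
\]
By the count in lemma \ref{count} and by proposition \ref{Ibound}, the range $\rho\le N^{4\delta}$ contributes $O(N^{1+24\delta+\eps})$. Therefore
\[
\sum_{p\sim N}\int_{N^{4\delta}}^{N^{5\delta}}J_p(\rho)\dx\rho\gg N^{1-6\eps}.
\]

Insert lemma \ref{small} and expand by \eqref{parseval} and \eqref{unfold}. By \eqref{ZC}, the terms $p^2\cZ_C(p\rho)$, $\cZ_C(\rho)$, and $p^{-1}$ contribute $O(N^{1-8\delta+\eps})$ in total. What remains is
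\[
\int_{N^{1+4\delta}}^{2N^{1+5\delta}}\int_0^\infty\sum_{b\ge N}(\log b)E_b(y,r)\,ry^2\dx y\dx r\gg N^{-1-6\eps}.
\]
By \eqref{decay}, we can restrict to $by/r\le N^\delta$, which forces $y\le2N^{6\delta}$. By \eqref{Eblock}, the range $y\le1$ then contributes $O(N^{-1-4\delta+\eps})$ and can be dropped. On the rest, $1/(yr^2)\le\nu$ and $ry^2\ll N^{1+17\delta}$. Lemma \ref{horocycle}(2) now shows that $\int_0^\nu\cZ\dx\nu'\gg N^{-2-24\delta}=\nu^{1+12\delta}$.
\end{proof}

\section{Fourier Coefficients of Quaternionic Forms}\label{quat}
\subsection{The Mean Square}
Let $F$ be a cuspidal quaternionic modular form of weight $k\ge1$ that is invariant under $K(\n)$. Its right translates by $K/K(\n)$ together make up a cusp form $\ph$ in our sense. For a binary cubic form $f$, let $|a(f)|^2$ be the average over these translates of the squared absolute value of the $f$th Fourier coefficient. This depends only on the $\SL_2(\Z)$-class of $f$. When $\n=1$, it is $|a(A)|^2$ for the cubic ring $A$ attached to $f$, and each ring gives one or two classes.

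We recall the expansion from \cite{Pol20}; see also \cite[\S3]{Pol18}. Only forms with $\disc f>0$ occur in it. Let $g$ lie in the Levi subgroup $\GL_2(\R)$ of $P$, with $\det g=\nu>0$ and $g\cdot i=z=x+iy$. Then
\begin{equation}\label{pollack}
|\ph_f(g)|^2=|a(f)|^2\nu^{2k+2}\,\mathcal K\big(\nu^{1/2}y^{-3/2}|f(z,1)|\big).
\end{equation}
Here $\mathcal K(t)$ is a fixed positive linear combination of the squared Bessel functions $K_v(2\pi t)^2$ with $|v|\le k$.

\begin{thm}\label{main}
Let $F$ be a non-zero, cuspidal, quaternionic modular form on $G_2$ of weight $k\ge1$ and any level. Then, summing over $\SL_2(\Z)$-classes,
\[
\sum_{0<\disc f\le X}|a(f)|^2=X^{k+1/2+o(1)}\qquad\text{as }X\to\infty.
\]
\end{thm}
\begin{proof}
The real binary cubic forms of a given positive discriminant make up one $\SL_2(\R)$-orbit, with stabilizers of order $3$. Unfolding \eqref{pollack} therefore gives
\begin{equation}\label{ZF}
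\cZ(\nu)\asymp\sum_f|a(f)|^2\nu^{2k+2}\mathcal W(\nu^2\disc f),
\end{equation}
where
\[
\mathcal W(t)=\int_{y>0}\mathcal K\big(t^{1/4}\Pi(z)\big)\frac{dx\,dy}{y^2},\qquad\Pi(z)=\frac{|z|}{\sqrt y}\cdot\frac{|z-1|}{\sqrt y}\cdot\frac1{\sqrt y}.
\]
Since $\mathcal W$ is bounded below on compact subsets of $(0,\infty)$, theorem \ref{upper} with $\nu\asymp X^{-1/2}$ gives
\[
X^{-k-1}\sum_{\disc f\sim X}|a(f)|^2\ll X^{-1/2+\eps}.
\]
This is the upper bound.

Any two of the three factors of $\Pi$ have product at least $1$. So $\Pi$ is at least its largest factor, which is $\ge1$ and $\gg e^{\dist(z,i)/2}$. In particular $\Pi^{-3}$ is integrable. As $\mathcal K(t)\ll t^{-2k-1}e^{-t}$, we get $\mathcal W(t)\ll t^{-k/2-1/4}\exp(-t^{1/4})$.

Every $\ph_\xi$ is a translate of some $\ph_{(b,0)}$, up to a unitary operator. So $\ph_Z\ne0$ and theorem \ref{lower} applies. Integrating \eqref{ZF} over $\nu\le X^{-1/2}$ gives
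\[
\sum_f\frac{|a(f)|^2}{(\disc f)^{k+1}}\min\Big(1,\frac{\disc f}X\Big)\gg X^{-1/2-\eps}.
\]
Fix a small $\delta>0$. By the upper bound, the terms with $\disc f\notin[X^{1-\delta},X^{1+\delta}]$ contribute $O(X^{-1/2-\delta/2+\eps})$. Therefore
\[
\sum_{\disc f\le X^{1+\delta}}|a(f)|^2\gg X^{(1-\delta)(k+1)-1/2-\eps}.
\]
Since $\delta$ was arbitrary, this is the lower bound.
\end{proof}

\subsection{Consequences}
Keeping a single term of the sum improves on the Hecke bound:

\begin{cor}\label{pointwise}
The Fourier coefficients of any cuspidal quaternionic modular form of weight $k$ on $G_2$ satisfy $a(f)\ll(\disc f)^{k/2+1/4+\eps}$.
\end{cor}

Next, let $F_0$ be a dihedral cusp form on $\GL_2$ of weight $2k$ and trivial character with $L(1/2,F_0)\ne0$, and let $(\eps_p)$ be a sequence of local signs, both as in \cite[Thm. 1.2]{BHLS25}. Let $\mathcal E$ be the set of totally real \'etale cubic algebras $E/\Q$ whose local signs, as defined there, are the $\eps_p$. Let $V_E$ be the two-dimensional Artin representation of $E$. That theorem produces a cuspidal quaternionic form of weight $k$ whose coefficient at the maximal order of each $E\in\mathcal E$ has squared absolute value $L(1/2,F_0\otimes V_E)(\disc E)^{k-1/2}$. Theorem \ref{main} and partial summation give:

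\begin{cor}\label{lindelof}
In this situation,
\[
\sum_{E\in\mathcal E,\ \disc E\le X}|L(1/2,F_0\otimes V_E)|\ll X^{1+\eps}.
\]
\end{cor}

\begin{note}
The method does not give an asymptotic formula in theorem \ref{main}. The horospheres carrying most cubic rings are only as large as the spaces that contain them, which is enough for bounds but too small for the usual equidistribution theorems. The individual bound $\disc(A)^{k/2-1/4+\eps}$ for maximal orders is not proved here either.
\end{note}

\begin{thebibliography}{BHLS25}

\bibitem[BHLS25]{BHLS25} P. Baki\'c, A. Horawa, S. D. Li-Huerta, and N. Sweeting, \emph{Gross's conjecture: the dihedral case}, arXiv:2510.03476.

\bibitem[BHS20]{BHS20} M. Bhargava, J. Hanke, and A. Shankar, \emph{The mean number of $2$-torsion elements in class groups of $n$-monogenized cubic fields}, arXiv:2010.15744.

\bibitem[BM93]{BM93} D. Barbasch and A. Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. \textbf{6} (1993).

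\bibitem[CHH88]{CHH88} M. Cowling, U. Haagerup, and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

\bibitem[Dal21]{Dal21} R. Dalal, \emph{Counting discrete, level-$1$, quaternionic automorphic representations on $G_2$}, arXiv preprint, 2021.

\bibitem[EMM98]{EMM98} A. Eskin, G. Margulis, and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998).

\bibitem[GGS02]{GGS02} W. T. Gan, B. Gross, and G. Savin, \emph{Fourier coefficients of modular forms on $G_2$}, Duke Math. J. \textbf{115} (2002).

\bibitem[Gro98]{Gro98} B. Gross, \emph{On the Satake isomorphism}, Galois representations in arithmetic algebraic geometry, Cambridge Univ. Press, 1998.

\bibitem[KY24]{KY24} H. H. Kim and T. Yamauchi, \emph{On the Fourier expansion of Gan--Gurevich lifts on the exceptional group of type $G_2$}, arXiv:2411.16953.

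\bibitem[McG26]{McG26} F. McGlade, \emph{On the vanishing and cuspidality of $D_4$ modular forms}, arXiv:2601.21071.

\bibitem[Mui97]{Mui97} G. Mui\'c, \emph{The unitary dual of $p$-adic $G_2$}, Duke Math. J. \textbf{90} (1997).

\bibitem[Oh02]{Oh02} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002).

\bibitem[Pol18]{Pol18} A. Pollack, \emph{Modular forms on $G_2$ and their standard $L$-function}, arXiv:1807.03884.

\bibitem[Pol20]{Pol20} A. Pollack, \emph{The Fourier expansion of modular forms on quaternionic exceptional groups}, Duke Math. J. \textbf{169} (2020).

\bibitem[Pol22]{Pol22} A. Pollack, \emph{Exceptional theta functions and arithmeticity of modular forms on $G_2$}, arXiv:2211.05280.

\end{thebibliography}

\end{document}
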